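# Erpenbeck's criterion is equivalent to nonlinear stability of ZND detonations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an overdriven ZND detonation of arbitrary strength and heat release in the inviscid reactive Euler equations. We prove that it is nonlinearly stable under small $BV$ perturbations, with a linear bound, if and only if it satisfies Erpenbeck's spectral condition. An unstable root gives nonlinear instability. We also prove that the spectral condition holds for every overdriven ideal-gas detonation with $1<\gamma\le5/3$ and zero activation energy. The criterion covers both unsteady planar detonations and steady two-dimensional oblique detonations.

## 1. Introduction

### 1.1 Setting

We study

$$u_t+f(u)_x=z\,g(u),\qquad z_t=-\varphi(u)z,\qquad u\in\mathbb R^n,\tag{1}$$

also written $U_t+F(U)_x=G(U)$ with $U=(u,z)$. The main example is the reactive Euler system in Lagrangian coordinates,

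$$\tau_t-v_x=0,\quad v_t+p_x=0,\quad \Big(\frac{p\tau}{\gamma-1}+\frac{v^2}2\Big)_t+(pv)_x=q\varphi z,\quad z_t=-\varphi z.\tag{2}$$

Here $q$ is the heat release, and the rate $\varphi$ vanishes below an ignition temperature. The steady two-dimensional system of Chen, Xiao and Zhang [1] also has the form (1); see Section 7.

An *overdriven ZND wave* is a travelling wave $\bar U(y)$, $y=x-st$, with a single jump $[\bar U]=\bar U(0+)-\bar U(0-)$, such that the following hold.

**(H1)** For $y>0$, $\bar U=U_+=(u_+,z_+)$ with $z_+>0$, and $g,\varphi$ vanish near $u_+$. For $y\le0$, $\bar U$ is smooth and tends to $(u_-,0)$, with $\varphi(u_-)>0$. The functions $f,g,\varphi$ are smooth near the closure of the range of $\bar u$.

**(H2)** There, $Df$ has eigenvalues $\mu_1<0=\mu_2=\dots=\mu_{n-1}<\mu_n$ and a smooth eigenbasis $r_i$ with dual basis $l_i$. The fields $1$ and $n$ are genuinely nonlinear, and $r_2,\dots,r_{n-1}$ commute. There is an entropy pair $(\eta,\eta_f)$ with $D^2\eta>0$.

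**(H3)** The jump satisfies the Rankine–Hugoniot conditions, the strict entropy inequality, and Majda's condition $l_n(\bar u(0-))[\bar u]\ne0$. Moreover $\mu_n(u_+)<s<\mu_n(\bar u(y))$ for $-\infty\le y\le0$.

The classical overdriven waves of (2) satisfy these hypotheses. Nothing is assumed small. An *entropy solution* is a weak solution with $\eta_t+(\eta_f)_x\le z\,D\eta\,g$.

On $y\le0$ put $A=DF(\bar U)-s$ and $E=DG(\bar U)$. Let $\Psi(y,\lambda)$ be the row solution of

$$\Psi'A=\Psi(\lambda-E)\tag{3}$$

that decays at $-\infty$ when $\operatorname{Re}\lambda>0$. It is normalized and continued in Lemma 4. Define

$$\Delta(\lambda)=\Psi(0,\lambda)[\bar U]+\int_{-\infty}^0\Psi\,\bar U'\,dy .$$

Since $(\Psi A\bar U')'=\lambda\Psi\bar U'$, we have $\lambda\Delta=\Psi(0,\lambda)\big(\lambda[\bar U]+G(\bar U(0-))\big)$. This is Erpenbeck's stability function [7], in the form used in [9]. The standard spectral condition says that its only zero in $\operatorname{Re}\lambda\ge0$ is a simple zero at the origin:

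$$\Delta(\lambda)\neq0\quad\text{for }\operatorname{Re}\lambda\ge0.\tag{E}$$

### 1.2 Results

Fix any $\kappa$ with $0<12\kappa<\varphi(u_-)/s$, and let $\rho=e^{\kappa y}$. With $\|\cdot\|_{BV}=\sup|\cdot|+TV$, set

$$\|(\tilde u,\tilde z)\|=\|(\tilde u,\rho^{-6}\tilde z)\|_{BV(-\infty,0)}+\|(\tilde u,\tilde z)\|_{BV(0,\infty)}.$$

Initial data $U^{in}$ are always assumed to satisfy $\rho^{-6}z^{in}\to0$ at $-\infty$: the gas far behind the front is burnt. We write $\varepsilon=\|U^{in}-\bar U\|$. Solutions will have a Lipschitz front $X(t)$, with $X(0)=0$ and speed $\sigma=X'$. We regard $U(t)$ as a function of $y=x-X(t)$.

**Theorem 1.** *For an overdriven ZND wave, (E) is equivalent to the following statement.*

**(S)** *There are $\varepsilon_0,C>0$ such that every datum with $\varepsilon\le\varepsilon_0$ has a global entropy solution satisfying*
$$\sup_{t\ge0}\|U(t)-\bar U\|+\|\sigma-s\|_{BV(0,\infty)}\le C\varepsilon .$$

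*Under (E), the solution constructed below converges in $L^1_{loc}$, as $t\to\infty$, to a ZND profile with upstream state $U^{in}(+\infty)$ and speed $\lim\sigma(t)$. If $U^{in}-\bar U\to0$ at $\pm\infty$, the limit is $\bar U$ and $\sigma(t)\to s$.*

**Theorem 2.** *Suppose $\Delta$ has a zero with positive real part. Then there are $\delta_0>0$ and $U_1\in C_c^\infty(-\infty,0)$ such that, for all small $\varepsilon$, the datum $\bar U+\varepsilon U_1$ has an entropy solution with $|\sigma-s|\ge\delta_0$ at some time $O(\log(1/\varepsilon))$.*

**Theorem 3.** *Consider (2) with $1<\gamma\le5/3$ and any $q\ge0$. Suppose $\varphi$ is a positive constant above the ignition temperature. Then every overdriven ZND wave whose reaction zone lies strictly above that temperature satisfies (E), and hence (S). For each such wave, this remains true with an Arrhenius factor of sufficiently small activation energy.*

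Section 7 deduces the stability of hypersonic oblique detonations with arbitrary heat release.

### 1.3 Previous work

Erpenbeck introduced his criterion in 1962 [7]. It has been evaluated extensively by numerical methods, which show both stable and unstable waves [8,10]. With viscosity, spectral stability implies nonlinear stability [11]. For the inviscid equations, Zumbrun's survey [10] lists the absence of a corresponding nonlinear theory as a basic issue. Results for piecewise smooth solutions of dissipative balance laws, such as [14,15], do not apply. The burnt gas has no damping, and small smooth perturbations can form new shocks [13].

The global $BV$ theory began with Chen and Wagner [2]. It was extended to steady flows in [1,3] and to well-posedness in [4]. These works need a reaction rate bounded below, so that the reactant disappears uniformly. Hu and Kuang [5] allow an ignition temperature and a strong leading shock. Their background is an inert shock, and the reactant is small in $BV$ and integrable. Piecewise smooth solutions of a piston problem are constructed in [6]. To my knowledge, no earlier result derives nonlinear stability of an inviscid ZND wave from (E).

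Condition (E) was proved for small heat release and for high overdrive in [9]. At zero activation energy it was proved for Majda's scalar model in [12], and observed numerically for (2) in [10].

We do not treat uniqueness, walls, the Chapman–Jouguet endpoint, or unsteady multidimensional perturbations.

### 1.4 Method

A Glimm functional sees only absolute values of waves, whereas (E) expresses cancellation. We therefore separate two estimates.

1. A nonlocal change of unknown removes the scattering of outgoing waves back toward the front. A Glimm functional then bounds the total variation by a lower-order quantity, with no spectral assumption.
2. For the exact solution, (E) bounds that lower-order quantity.

The first step is a $BV$ counterpart of the damping estimates in [14,15]. It is related to Dafermos's redistribution of damping [16], and uses Glimm's scheme [18] with source splitting [17].

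## 2. The stability function

On $y<0$ we use $W=(u,Z)$ with $Z=\rho^{-6}z$. Then (1) becomes

$$W_t+(F(W)-\sigma W)_y=\mathcal G(y,\sigma,W):=\big(\rho^6Zg(u),\,(6\kappa\sigma-\varphi(u))Z\big).\tag{4}$$

Give the reactant the index $0$, with $\mu_0=0$ and $r_0=(0,1)$. Let $R(y)$ have columns $r_i(\bar u(y))$, $0\le i\le n$, and let $l_i$ be the rows of $R^{-1}$. The speeds $a_i=\mu_i(\bar u)-s$ are bounded away from zero, and only $a_n$ is positive.

For $p=(p_1,p_2)$ near $\bar p=(\bar W(0-),s)$, let $P(y;p)$ be the steady solution of (4) with $\sigma=p_2$ and $P(0;p)=p_1$. Near $u_-$ its orbit solves $du/dz=p_2(Df-p_2)^{-1}g/\varphi$, which is regular at $z=0$, while $z'=\varphi z/p_2$. Hence $z$, $u'$ and all their $(y,p)$-derivatives are $O(\rho^{12})$. In particular $P_y$ and the $Z$-component of $P$ are $O(\rho^6)$, together with their derivatives. It follows that

$$b:=R^{-1}\big(\mathcal G_W(y,s,\bar W)R-(AR)'\big)=-b_*e_0e_0^{\mathsf T}+O(\rho^6),\qquad b_*=\varphi(u_-)-6\kappa s>0.\tag{5}$$

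Put $\vartheta(y)=\int_0^y dy'/a_n$.

**Lemma 4.** *There is $\nu_1>0$ such that, for $\operatorname{Re}\lambda\ge-\nu_1$, equation (3) has a solution holomorphic in $\lambda$ of the form*
$$\Psi=e^{\lambda\vartheta}\Big(\rho^{-6}\psi_0l_0+\sum_{i\ge1}\psi_il_i\Big),\qquad |\psi-e_n|\le C\rho^6,\qquad |e^{\lambda\vartheta}|\le\rho^{-1}.$$
*In this half-plane $\Delta=\Delta_\infty+O(|\lambda|^{-1})$ with $\Delta_\infty\ne0$. Condition (E) persists under small smooth changes of the system and the wave.*

*Proof.* By (5), equation (3) becomes
$$\psi_i'=-(\lambda d_i+\delta_{i0}b_*/s)\psi_i+(\psi\Theta)_i,\qquad d_i=a_n^{-1}-a_i^{-1},\qquad |\Theta|+|\Theta'|\le C\rho^6.$$
Here $d_n=0$ and $d_i>1/a_n$ for $i\ne n$. Choose $\nu_1$ with $\nu_1\sup d_i<\kappa$, and integrate from $-\infty$ with limit $e_n$. The diagonal propagators are bounded by $e^{\kappa(y-y')}$. The Volterra series therefore converges uniformly in $\lambda$ and gives the stated bounds.

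We have $\psi_n'=O(\rho^6)$ uniformly in $\lambda$. For $i\ne n$, one integration by parts shows that the term forced by $\psi_n$ is $O(\rho^6/|\lambda|)$. Gronwall's inequality gives $\psi_i=O(\rho^6/|\lambda|)$, and then $\psi_n=\exp\int_{-\infty}^y\Theta_{nn}+O(|\lambda|^{-1})$. Another integration by parts gives $\int\Psi\bar U'=O(|\lambda|^{-1})$. Thus $\Delta_\infty$ is a nonzero multiple of $l_n(0)[\bar U]$.

These bounds are uniform in parameters, and $\Delta$ depends continuously on parameters, locally uniformly in $\lambda$. This proves the last assertion. ∎

Let $U_\lambda$ solve
$$\lambda U_\lambda+(AU_\lambda)'=EU_\lambda+\bar U',\qquad AU_\lambda(0)=-[\bar U].$$
Then $(\Psi AU_\lambda)'=\Psi\bar U'$, so

$$\Delta(\lambda)=-\lim_{y\to-\infty}\Psi AU_\lambda.\tag{6}$$

For $\lambda=0$, $U_\lambda$ is the derivative of the profile with respect to its speed, with $U_+$ fixed. Hence

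$$\Delta(0)=-a_n(-\infty)\,l_n(u_-)\,\partial_su_-.\tag{7}$$

## 3. A damping estimate in BV

This section does not use (E). Write $W_*(t)=W(t,0-)$ and $U^+(t)=U(t,0+)$. Define $p(t)$ and $v$ by
$$\dot p=(W_*,\sigma)-p,\qquad p(0)=\bar p,\qquad v=W-P(y;p(t)).$$
Then (4) is equivalent to

$$v_t+\mathcal F_y=\mathcal H,\qquad v(t,0-)=\dot p_1,\tag{8}$$

where
$$\mathcal F=F(P+v)-F(P)-\sigma v,\qquad \mathcal H=\mathcal G(y,\sigma,P+v)-\mathcal G(y,p_2,P)+\dot p_2P_y-P_p\dot p .$$

The estimate contains a large parameter $L$. **Constants $C,c$ are independent of $L$; constants $C_L$ may depend on it.**

**Proposition 5.** *There is $L_0$ such that for each $L\ge1$ there are $C_L^0\ge1$ and $\delta_L>0$ with the following property. If $C_L^0\varepsilon<\delta\le\delta_L$, there is an entropy solution on an interval $[0,T^*)$, $0<T^*\le\infty$, for which*
$$N(T)=C_L^0\varepsilon+\int_0^T\Big(|\dot p|+\int_{-L_0}^0|v|\,dy\Big)dt$$
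*satisfies $N\le\delta$, with $N(T^*)=\delta$ if $T^*<\infty$. For $T<T^*$,*

$$\|U(T)-\bar U\|+\|(W_*,\sigma)-\bar p\|_{BV(0,T)}+\int_0^T\!\!\int_{y<0}\rho|W_t|\le CN(T),\tag{9}$$

$$\int_0^T\!\!\int_{-L-1}^{-L}|l_nW_t|\le Ce^{-2\kappa L}N(T),\tag{10}$$

$$\|U^+-U_+\|_{BV(0,T)}+\int_0^T\!\!\int_{y>0}e^{-y}|U_t|\le C\varepsilon.\tag{11}$$

Derivatives here are measures. The proof has six steps.

### Step 1. Change of unknown

Define a row vector $\omega=O(\rho^6)$ by $\omega_n=0$ and $\omega_i=b_{ni}/(a_n-a_i)$ for $i\neq n$. Put $\tilde\omega=\omega R^{-1}$ and $\mathcal K\phi=\rho^4\int_0^y\rho^{-4}\phi$. Introduce $V$ by
$$v=R(V+\zeta e_n),\qquad \zeta=\mathcal K(\omega V)=\mathcal K(\tilde\omega v).$$
The two formulas for $\zeta$ agree because $\omega_n=0$. Note that $\zeta(0)=0$. Integration by parts gives

$$\mathcal K\big(\tilde\omega(\mathcal H-\mathcal F_y)\big)=J-\tilde\omega\mathcal F,\qquad J:=\rho^4\tilde\omega(0)\mathcal F_*+\mathcal K\big((\tilde\omega'-4\kappa\tilde\omega)\mathcal F+\tilde\omega\mathcal H\big),\tag{12}$$

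where $\mathcal F_*=F(W_*)-F(p_1)-\sigma\dot p_1$.

Given $V(\cdot),p,W_*,\sigma$, regard $\zeta$ and $J$ as fixed functions of $y$. For a free vector $Y$, set $\mathcal W(y,Y)=P+R(Y+\zeta e_n)$ and
$$\begin{aligned}S(y,Y)={}&R^{-1}\Big[\mathcal G(y,\sigma,\mathcal W)-(DF(\mathcal W)-\sigma)\big(P_y+R'(Y+\zeta e_n)+(\omega Y+4\kappa\zeta)r_n\big)-P_p\dot p\Big]\\&+\big(\tilde\omega\,\mathcal F|_{v=\mathcal W-P}-J\big)e_n .\end{aligned}$$
For smooth solutions, (4) becomes $V_t+R^{-1}(DF-\sigma)RV_y=S(y,V)$. We discretize this equation, and recover (4) in Step 6.

The function $S$ vanishes when $Y,\zeta,J,\dot p$ vanish. At the background wave its $Y$-derivative is $M=b+e_n\omega\operatorname{diag}(a_i-a_n)$. By the choice of $\omega$,

$$M=-b_*e_0e_0^{\mathsf T}+O(\rho^6),\qquad M_{ni}=0\quad(i\ne n).\tag{13}$$

### Step 2. The scheme

We use the following classical facts [18,19], which hold uniformly near the profile.

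- The signed wave strengths of a small Riemann problem are $C^{2,1}$ functions of its two states. Strengths add along a rarefaction.
- Two consecutive small fans with strengths $\alpha',\alpha''$ resolve into strengths $\alpha'+\alpha''+O(Q(\alpha',\alpha''))$. Here $Q(\alpha',\alpha'')$ is the sum of the products of the absolute strengths of approaching waves.

Contact waves do not approach each other, since their fields commute. Reactant waves decouple and are omitted from $Q$.

Let $y_j=jh$ and $I_j=(y_j,y_{j+1})$. The time step $k$ is a fixed small multiple of $h$, so that waves travel less than $h/2$ per step. The discrete state consists of $p$, values $V_j$ on $I_j$ for $j<0$, and values $U_j$ on $I_j$ for $j\ge0$. We write $U^+$ for the value on $I_0$. Initially $p=\bar p$, and the cell values are averages of the data, transformed as in Step 1 on $y<0$. Superscripts denote components.

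At $y_j<0$, solve the Riemann problem for $F$ with states $\mathcal W(y_j,V_{j-1})$ and $\mathcal W(y_j,V_j)$. At $y_j>0$, use $U_{j-1}$ and $U_j$. Call the strengths $\alpha_j$.

At $y=0$, use $\mathcal W(0,V_{-1})$ and $U^+$. The vectors $a_ir_i$ $(i<n)$ and $[\bar U]$ are independent by (H3). The implicit function theorem therefore gives weak waves $\alpha_0$ of the families $i<n$, followed by a strong shock. Call its left state $W_*$ and its speed $\sigma$. All these depend Lipschitz continuously on the two states.

Put $\dot p=(W_*,\sigma)-p$, and subtract $\sigma$ from all wave speeds. Convert the weak fan at each $y_j\le0$ to $V$-values by inverting $\mathcal W(y_j,\cdot)$. After time $k$, sample at the points $y_j+\theta h$. Here $\theta$ is uniform on $(0,1)$, and independent at different steps.

On the right, the samples are the new values. On the left, call them $\tilde V_j$ and set
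$$V_j^{new}=\tilde V_j+kS(y_j,\tilde V_j),\qquad p^{new}=p+k\dot p .$$
We write $\mathsf d$ for the increment of a quantity over one step.

### Step 3. Bounds on the coefficients

Assume for now that

$$|p-\bar p|+|\dot p|+\|V\|_{BV}+\|U-U_+\|_{BV(0,\infty)}\le\delta_1,\tag{14}$$

with $\delta_1$ small depending on $L$. Define
$$m=|\dot p|+\int\rho^2|V|,\qquad \mathcal D=\sum_{j\le0}\big(\rho(y_j)|\alpha_j|+|\alpha_j^0|\big)+\sum_{-L-2\le y_j\le0}\rho(y_j)^{-2}|\alpha_j^n| .$$

The strengths of the fan joining $\mathcal W(y,Y)$ to $\mathcal W(y,Y')$ have the form $\mathcal M(Y'-Y)$. The matrix $\mathcal M$ is block diagonal, acts as $1$ on the reactant component, and equals $I$ at the background wave for every $y$. It is $C^{1,1}$ in the states. Since $\partial_y\mathcal W-\bar W'=O(\delta_1\rho)$ and $\bar W',R'=O(\rho)$,

$$|\mathcal M-I|\le C\delta_1,\qquad|\partial_y\mathcal M|\le C\delta_1\rho .\tag{15}$$

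We have $|V_{-1}|\le C(|\dot p|+|\alpha_0|)$, and the scheme preserves $V^0(-\infty)=0$. Summing jumps gives

$$\sup\rho|V|+\sup|V^0|\le C(\mathcal D+|\dot p|).\tag{16}$$

The same bound holds for $\tilde V$. Also $\int\rho|\tilde V-V|\le Ch\mathcal D$.

From the definitions, $|\zeta|+|J|\le C\rho^4m$ and $|\zeta'|+|J'|\le C(\rho^4m+\rho^6|V|)$. Inspection of $S$ now gives, for any vector $\beta$,

$$\begin{aligned}|(S+R^{-1}P_p\dot p)^i|&\le C(\rho^6|Y|+\rho^4m+\delta_{i0}|Y^0|),\\ |\partial_yS|&\le C(\rho^6|Y|+\rho^6|V(y)|+\rho^4m),\\ |(\partial_YS-M)\beta|&\le C(\delta_1\rho+|Y^0|)|\beta|+C\delta_1|\beta^0|.\end{aligned}\tag{17}$$

The terms without a factor $\rho$ come from $(6\kappa\sigma-\varphi(u))Y^0$. In particular,

$$\sup|S(\cdot,\tilde V)|\le C(\mathcal D+m),\qquad|\mathsf d\zeta|\le Ck\rho^4(\mathcal D+m).\tag{18}$$

### Step 4. One time step

*Interior nodes.* Sampling assigns each wave, or portion of a rarefaction, to its own node or to an adjacent one. A portion with speed $a$ moves by $h\operatorname{sign}a$ with probability $|a|k/h$.

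A node $j<0$ receives two consecutive partial fans $\alpha_j',\alpha_j''$, possibly empty. Put $Q_j=Q(\alpha_j',\alpha_j'')$ and $\hat\alpha_j=|\alpha_j'|+|\alpha_j''|$, taken componentwise. We claim that

$$\alpha_j^{new}=(I+kM(y_j))(\alpha_j'+\alpha_j'')+\mathcal E_j,\tag{19}$$

where
$$|\mathcal E_j|\le CQ_j+Ck\big(\delta_1\rho(y_j)+\mathcal D+m\big)|\hat\alpha_j|+Ck\delta_1\hat\alpha_j^0+C\int_{I_{j-1}}|\partial_yS(y,\tilde V_{j-1})|\,dy .$$
There are four contributions.

1. Moving a partial fan to the adjacent node changes its strengths by $O(h\delta_1\rho|\hat\alpha_j|)$, by (15).
2. Merging the two partial fans costs $O(Q_j)$.
3. The source changes the jump of $V$ by $k\big(S(y_j,\tilde V_j)-S(y_{j-1},\tilde V_{j-1})\big)$. By (16) and (17), this gives the term $kM$ and errors of the stated form. We use here that $\mathcal M$ commutes with $e_0e_0^{\mathsf T}$.
4. Updating the states, $p$ and $\zeta$ changes $\mathcal M$ by $O(k(\mathcal D+m))$, by (18).

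*The front.* Let $\alpha_0''$ be the part of the weak fan at $0$ that stays there. Let $\beta_{in}$ be the absolute strength of the $n$-wave arriving from $y_{-1}$. Since $\zeta(0)=0$, the left Riemann state is $p_1+R(0)V_{-1}$. By (17), $|S(y_{-1},\tilde V_{-1})|\le C(m+|\alpha_0|+\beta_{in})$. Lipschitz dependence gives

$$|\alpha_0^{new}-\alpha_0''|+|\mathsf d\sigma|+|\mathsf dW_*|\le C\big(\beta_{in}+|\mathsf dU^+|+km+k|\alpha_0|\big).\tag{20}$$

*Weights.* Choose a smooth nonincreasing $\chi_L$ with $1\le\chi_L\le\rho^{-2}$, equal to $\rho^{-2}$ on $[-L-2,0]$ and constant near $-\infty$. Put
$$w_i=e^{K\rho}\quad(i\ne n),\qquad w_n=K_1e^{-K\rho}\chi_L,$$
and
$$\Gamma_i=\tfrac12a_iw_i'+M_{ii}w_i+\sum_{l\ne i}|M_{li}|w_l .$$
By (13), $w_n$ does not occur in $\Gamma_i$ for $i\ne n$. This is the purpose of Step 1. Therefore
$$\begin{aligned}\Gamma_i&\le-(cK-C)\rho w_i-b_*\delta_{i0}\qquad(i\ne n),\\ \Gamma_n&\le-(cK-C)\rho w_n-c\,\mathbf 1_{[-L-2,0]}w_n+Ce^K\rho .\end{aligned}$$

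First take $K$ so large that $cK-C$ exceeds a large multiple of the constant in (20). Then take $K_1$ so large that $w_n(0)=K_1e^{-K}$ is a large multiple of $e^K$. Both choices are independent of $L$, and $1\le w_i\le\min(C\rho^{-2},C_L)$.

*The functional.* Let $\mathcal L=\sum_{j\le0}\sum_iw_i(y_j)|\alpha_j^i|$. Let $Q$ be the sum of the products of absolute strengths of approaching weak waves at nodes $j\le0$.

Consider an $i$-wave portion of absolute strength $\beta$ assigned from $y$ to $y'$. Its contribution to $\mathcal L^{new}$ through the main term of (19) is at most
$$\beta\Big(w_i(y')+kM_{ii}w_i(y)+k\sum_{l\neq i}|M_{li}|w_l(y)+C_Lhk\Big).$$
Its speed is $a_i+O(\delta_1)$, and $a_iw_i'\le0$. So the conditional mean of $w_i(y')-w_i(y)$ is at most $\frac k2a_iw_i'+C_Lhk$. Let $\xi$ be the sum of the quantities $\beta(w_i(y')-w_i(y))$, minus its conditional mean. It is a martingale difference with $|\xi|\le C_Lh$.

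By (17) and the two upper bounds on the weights,
$$\sum_{j<0}\max_iw_i(y_j)\,|\mathcal E_j|\le C_L\sum Q_j+C_L\delta_1k(\mathcal D+m)+Ckm+C_Lhk .$$
In (20), the term $\beta_{in}$ is absorbed by the disappearance of the incoming wave, whose weight is $w_n(0)$. The term $k|\alpha_0|$ is absorbed by $k\sum_i\Gamma_i(0)|\alpha_0^i|$.

Sampling preserves the order of the waves, so (19) and (20) also give
$$\mathsf dQ\le-\sum Q_j+C\delta_1\Big(\sum Q_j+k(\mathcal D+m)+\beta_{in}+|\mathsf dU^+|\Big).$$
Set $\Phi=\mathcal L+K_2Q$. Choose $K_2$ large depending on $L$, and then $\delta_1$ small. We obtain

$$\mathsf d\Phi+|\mathsf d\sigma|+|\mathsf dW_*|+ck\mathcal D\le Ckm+C|\mathsf dU^+|+\xi+C_Lhk .\tag{21}$$

Put $m_0=|\dot p|+\int_{-L_0}^0|v|$. By (16) and $\zeta=\mathcal K(\tilde\omega v)$, we have $m\le Cm_0+Ce^{-\kappa L_0}\mathcal D$. Fix $L_0$, independently of $L$, so large that (21) holds with $m_0$ in place of $m$.

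On $y>0$ there is no source and all waves move left. Use the weight $2-e^{-y}$ for all families, and let $\Phi_+$ be the resulting Glimm functional. The same computation gives another martingale difference $\xi_+=O(h)$ with

$$\mathsf d\Phi_++c|\mathsf dU^+|+ck\sum_{j>0}e^{-y_j}|\alpha_j|\le\xi_++Chk.\tag{22}$$

### Step 5. Summation

Let $N_h=C_L^0\varepsilon+\sum km_0$, summed over the completed steps. Stop the scheme as soon as $N_h\ge\delta$, or the time exceeds $h^{-1/4}$, or $|\sum\xi|+|\sum\xi_+|>h^{1/4}$. By Doob's inequality the last event has probability $O(h^{1/4})$.

Choose $C_L^0$ so that initially $\Phi\le C_L^0\varepsilon$. Summing (22) bounds $\Phi_+$ and its accumulated dissipation by $C\varepsilon+o(1)$. Summing (21) then gives

$$\Phi+\sum\big(|\mathsf d\sigma|+|\mathsf dW_*|+k\mathcal D+km\big)\le CN_h+o(1)\qquad(h\to0).\tag{23}$$

The vector $p$ is a convex combination of $\bar p$ and past values of $(W_*,\sigma)$. So the left side of (14) is at most $CN_h+o(1)$, with $C$ independent of $\delta_1$. Take $\delta_1$ to be a fixed large multiple of $\delta$, and $\delta_L$ small. Then (14) holds by induction up to the stopping time.

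Let $W_h(y)=\mathcal W(y,V(y))$. By (15)–(18),
$$\int\rho\,|\mathsf dW_h|\le Ck(\mathcal D+m)+C_Lhk,$$
$$\int_{-L-1}^{-L}|l_n\mathsf dW_h|\le Ck\big(e^{-2\kappa L}+\delta_1e^{\kappa L}\big)(\mathcal D+m)+C_Lhk .$$
For the second bound, sampling changes $V^n$ by at most $|\alpha^n|+C\delta_1|\alpha|$, taken at the adjacent nodes. The terms $kP_p\dot p$ from $P$ and from $S$ cancel, and the remaining terms are $O(k\rho^4(\mathcal D+m))$. We may assume $\delta_1\le e^{-3\kappa L}$.

### Step 6. Passage to the limit

Let $(\tilde\eta,\tilde\eta_f)$ be the entropy pair, or plus or minus a component of $(W,F(W))$. In each time strip, consider the function on $y<0$ that equals the fan from $y_j$ on $|y-y_j|<h/2$. The distribution $\tilde\eta_t+(\tilde\eta_f-\sigma\tilde\eta)_y$ is nonpositive inside the fans. It has three other parts:

- at the midpoint of $I_j$, the state jumps by $\int_{I_j}\partial_y\mathcal W(y,V_j)\,dy$;
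- at the end of the step, the state is sampled;
- the state then changes by $kRS+kP_p\dot p+r_n\mathsf d\zeta+O(k^2)$.

Against a test function, the sampling errors are martingale differences of size $O(h)$, up to $O(h^2)$ per step. Their sum has variance $O(h)$. We can therefore choose $h\to0$ and realizations for which the third stopping event does not occur, and these errors tend to zero for a countable dense set of test functions.

The approximations are bounded in $BV$, and Lipschitz in time into $L^1_{loc}$ up to $O(h)$. Along a subsequence, the stopping times converge to some $T^*$, the functions $V,W_*,\sigma,U^+$ converge in $L^1_{loc}$, and $N_h\to N$. Since $m_0\le C\delta$, we have $T^*>0$, and $N(T^*)=\delta$ if $T^*<\infty$.

The quotients $\mathsf d\zeta/k$ are bounded by (18) and converge weak-$*$ to $\zeta_t$. All other factors converge strongly. Taylor's formula and the definition of $S$ give
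$$\tilde\eta(W)_t+(\tilde\eta_f-\sigma\tilde\eta)(W)_y\le D\tilde\eta(W)\,(\mathcal G+\mathfrak e\,r_n),\qquad \mathfrak e=\zeta_t-J+\tilde\omega\mathcal F .$$
This holds up to $y=0$, with the boundary flux of $W_*$. Since $F-\sigma\,\mathrm{id}$ is locally injective, $W_*$ is the trace of $W$.

The linear choices of $\tilde\eta$ give $v_t+\mathcal F_y=\mathcal H+\mathfrak e\,r_n$. Apply $\mathcal K(\tilde\omega\,\cdot)$, and use $\tilde\omega r_n=0$ and (12). The result is $\zeta_t=J-\tilde\omega\mathcal F$, so $\mathfrak e=0$.

The limit on $y>0$ is treated in the same way, without a source. The jump and entropy conditions for $(W_*,U^+,\sigma)$ pass to the limit. Hence $U$ is an entropy solution. Estimates (9)–(11) follow from Step 5 by lower semicontinuity. This proves Proposition 5. ∎

## 4. Proof that (E) implies (S)

Extend all perturbations, including $\sigma-s$, by zero to $t<0$. Time derivatives then include initial jumps of size $O(\varepsilon)$. Let $\varrho\ge0$ be smooth, supported in $(0,\iota)$, with integral $1$. Convolutions are in time.

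**Lemma 6.** *Fix $\varrho$ with $\iota$ small enough, independently of $L$. For small $\delta$, the solution of Proposition 5 satisfies*
$$N(T)\le C\big(C_L^0\varepsilon+\|\varrho*\dot\sigma\|_{L^1(0,T)}\big).$$

*Proof.* On $[-L_0,0]$ there are smooth matrices $B_1(y),B_2(y)$ such that
$$v=A^{-1}\mathcal F+O(\delta|v|),\qquad\mathcal H=B_1\mathcal F+B_2\dot p+O(\delta|v|+\delta|\dot p|).$$
By (8), $Y=\varrho*\mathcal F$ solves
$$Y_y+A^{-1}Y_t=B_1Y+B_2\,\varrho*\dot p,\qquad Y(t,0)=A(0)\,\varrho*\dot p_1,$$
up to errors whose $L^1$ norm on $t<T$ is at most $C\varepsilon+C_\varrho\delta N(T)$.

Diagonalize with $R$ and integrate along characteristics from $y=0$ to the left, in the region $t<T-|y|/\min a_n$. Put $t_0=L_0/\min a_n$. Gronwall's inequality in $y$ gives
$$\int_{t<T-t_0}\int_{-L_0}^0|\varrho*v|\le C\|\varrho*\dot p\|_{L^1(0,T)}+C\varepsilon+C_\varrho\delta N(T).$$

By (9), the time variations of $\dot p$ and of $v|_{[-L_0,0]}$ are at most $CN(T)$. Removing the convolution from either therefore costs $C\iota N(T)$. Also $N'\le CN$ by (9), so $N(T)\le CN((T-t_0)_+)$. Thus
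$$N(T)\le C\big(C_L^0\varepsilon+\|\varrho*\dot p\|_{L^1(0,T)}\big)+(C\iota+C_\varrho\delta)N(T),$$
with $C$ independent of $\varrho$.

Finally, $\dot p=(e^{-t}\mathbf 1_{t>0})*\partial_t\big((W_*,\sigma)-\bar p\big)$. The jump conditions make $W_*$ a smooth function of $(U^+,\sigma)$. So $\dot W_*$ is a constant vector times $\dot\sigma$, plus a measure of mass $O(\varepsilon+\delta N)$. Choose $\iota$ small, and then $\delta$. ∎

We now derive an equation for the front. Let $\tilde U=U-\bar U$ and $\tilde\sigma=\sigma-s$. On $y<0$,
$$\tilde U_t+(A\tilde U+\mathcal N_1)_y=E\tilde U+\tilde\sigma\bar U'+\mathcal N_2,\qquad(A\tilde U+\mathcal N_1)(t,0-)=B-\tilde\sigma[\bar U],$$
where
$$\begin{gathered}\mathcal N_1=F(U)-F(\bar U)-DF(\bar U)\tilde U-\tilde\sigma\tilde U,\qquad \mathcal N_2=G(U)-G(\bar U)-E\tilde U,\\ B=F(U^+)-F(U_+)-\sigma(U^+-U_+).\end{gathered}$$

Let a hat denote $\int_0^Te^{-\lambda t}(\cdot)\,dt$. Take a smooth cutoff $\chi$, equal to $1$ on $[-L,0]$ and to $0$ for $y\le-L-1$, with $|\chi'|\le2$. Pairing the equation with $\chi\Psi$ and using (3) gives

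$$\begin{aligned}\Delta\,\hat{\tilde\sigma}={}&\int\chi\Psi\big(e^{-\lambda T}\tilde U(T)-\tilde U(0)\big)+\Psi(0)\hat B-\int\big((\chi\Psi)'\hat{\mathcal N}_1+\chi\Psi\hat{\mathcal N}_2\big)\\&-\int\chi'\Psi A\hat{\tilde U}+\hat{\tilde\sigma}\int(1-\chi)\Psi\bar U'.\end{aligned}\tag{24}$$

The Laplace transform $\hat\varrho$ of $\varrho$ decays faster than any power of $|\lambda|$ in right half-planes. The inversion formula therefore gives the following fact.

**(M)** If $H$ is holomorphic with $|H|\le H_0(1+|\lambda|)^2$ for $\operatorname{Re}\lambda\ge\nu$, then $\hat\varrho H$ is the transform of a function that vanishes for $t<0$ and is bounded by $C_{\varrho,\nu}H_0e^{\nu t}$.

Assume (E). By Lemma 4, after decreasing $\nu_1$, the function $1/\Delta$ is bounded on $\operatorname{Re}\lambda\ge-\nu_1$. Multiply (24) by $\lambda\hat\varrho/\Delta$, invert, and restrict to $t<T$. The left side becomes $\varrho*\dot\sigma$.

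On the right, the factor $\lambda$ differentiates each hatted function in time. By (M), all kernels are causal and integrable, so terms created at time $T$ do not contribute. The other terms have the following bounds in $L^1(0,T)$.

- The datum contributes $C_L\varepsilon$.
- The terms $B,\mathcal N_1,\mathcal N_2$ contribute $C_L(\varepsilon+\delta N)$, by (9) and (11). We use that the $\mathcal N_i$ have Lipschitz constant $O(\delta)$ in $(\tilde U,\tilde\sigma)$.
- Lemma 4 gives $\Psi A\tilde U=e^{\lambda\vartheta}(a_nl_n+O(\rho^6))(W-\bar W)$. By (9) and (10), the term with $\chi'$ contributes at most $C_L\varepsilon+Ce^{\kappa L}(e^{-2\kappa L}+e^{-5\kappa L})N$.
- The last term contributes $Ce^{-11\kappa L}N$.

Lemma 6 now yields
$$N(T)\le C_L\varepsilon+\big(Ce^{-\kappa L}+C_L\delta\big)N(T).$$
Fix $L$ large, and then $\delta$ small. Then $N(T)\le2C_L\varepsilon$ for all $T<T^*$. For small $\varepsilon$ this excludes $N(T^*)=\delta$. Hence $T^*=\infty$, and (9) gives (S). ∎

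## 5. Asymptotics, necessity and instability

We first record an estimate ahead of the front. Let $U_\infty=U^{in}(+\infty)$. On $y>0$ the entropy relative to $u_\infty$ is comparable to $|u-u_\infty|^2$. Its flux in the moving frame is comparable to $-|u-u_\infty|^2$, since all $\mu_i(u_+)<s$. Also $z(t,0+)=z^{in}(X(t))$. Integrating the entropy inequality over a triangle gives, for any solution as in (S),

$$\int_0^T|U^+-U_\infty|^2dt\le C\int_0^{CT}|U^{in}-U_\infty|^2dy .\tag{25}$$

### Convergence

By (9) and (11), the functions $\sigma,W_*,U^+$ have limits as $t\to\infty$, and $U(t)$ converges in $L^1_{loc}$. The limit is a steady solution with the limiting traces. Since $F-\sigma_\infty\mathrm{id}$ is locally invertible on each side, it is a ZND profile. By (25), its upstream state is $U_\infty$.

Suppose $U^{in}-\bar U\to0$ at $\pm\infty$. Put $d=|\sigma_\infty-s|$ and $w=u-u_-$. Let $\chi$ be a smooth cutoff equal to $1$ for $y<-Y-1$ and to $0$ for $y>-Y$. On the support of $\chi'$, the limit of $w$ is $(\sigma_\infty-s)\partial_su_-+O(d^2+e^{-\kappa Y})$. The source in (1) is $O(\rho^6)$. For any fixed $C_1$, the entropy inequality relative to $u_-$ gives, as $T\to\infty$,
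$$\sup_{t\le T}\int_{-C_1T}^0\chi|w|^2dy\le CT(d^2+e^{-\kappa Y})+o(T).$$

With $l=l_n(u_-)$ and $a=\mu_n(u_-)-\sigma_\infty$,
$$(lw)_t+\big(a\,lw+O(|w|^2+|\sigma-\sigma_\infty|)\big)_y=O(\rho^6).$$
Test this with $\chi(y)\phi((t-y/a)/T)$, where $\phi\in C_c^\infty(0,1)$ has integral $1$. The initial term is $o(T)$. Divide by $T$ and let $T\to\infty$ to obtain
$$d\,|l\,\partial_su_-|\le C(d^2+e^{-\kappa Y}).$$
By (7) and (E), $l\,\partial_su_-\ne0$. Let $Y\to\infty$. Since $d\le C\varepsilon$ is small, $d=0$.

### (S) implies (E)

Take data $\bar U+\varepsilon U_1$ with $U_1=0$ on $y>0$, and any solutions as in (S). By (25), $B=0$. For $\operatorname{Re}\lambda>0$, $\Psi$ decays exponentially, so we may let $L,T\to\infty$ in (24):
$$\Delta\hat{\tilde\sigma}=-\varepsilon\int\Psi U_1+O_\lambda(\varepsilon^2).$$
By (S), $|\lambda\hat{\tilde\sigma}|\le C\varepsilon\|U_1\|$. Letting $\varepsilon\to0$ gives
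$$\Big|\lambda\int\Psi U_1\Big|\le C\|U_1\|\,|\Delta(\lambda)| .$$
For compactly supported $U_1$ this extends to $\operatorname{Re}\lambda=0$. It excludes every zero $\lambda\ne0$ in the closed right half-plane.

For $U_1=(r_n(u_-),0)\mathbf 1_{y<0}$, the left side tends to $a_n(-\infty)>0$ as $\lambda\downarrow0$. Hence $\Delta(0)\ne0$. Theorem 1 is proved. ∎

### Proof of Theorem 2

By Lemma 4 there are finitely many unstable zeros. Let $\lambda_0$ be one with the largest real part $\nu_0>0$. Choose $\varrho$ in Lemma 6 with $\hat\varrho(\lambda_0)\ne0$. Choose a real $U_1\in C_c^\infty(-\infty,0)$ with $\|U_1\|=1$ and $\int\Psi(y,\lambda_0)U_1\ne0$.

Let $\Gamma(t)$ have Laplace transform $-\lambda\hat\varrho\,\Delta^{-1}\int\Psi U_1$. Shifting the contour gives
$$\Gamma(t)=t^je^{\nu_0t}(\Pi(t)+o(1)),$$
with $j\ge0$ and $\Pi$ a nonzero trigonometric polynomial. Translation preserves the moduli of its coefficients, so $\inf_t\int_{t-1}^t|\Pi|>0$. Put $a_\varepsilon(t)=\varepsilon(1+t)^je^{\nu_0t}$.

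Apply Proposition 5 with $L=1$. The solution is constant ahead of the front, and $|\mathcal N_i(t)|\le CN(t)^2$. Use (24) with $\chi=1$, and (M) with $\nu=3\nu_0/2$:
$$|\varrho*\dot\sigma(t)-\varepsilon\Gamma(t)|\le C\int_0^te^{3\nu_0(t-t')/2}N(t')^2dt' .$$
Lemma 6 and a continuity argument give $N\le Ca_\varepsilon<\delta$ as long as $a_\varepsilon\le\delta'$, for a small fixed $\delta'$. So the solution exists beyond the time $T_\varepsilon=O(\log(1/\varepsilon))$ at which $a_\varepsilon=\delta'$. For small $\varepsilon$,
$$\int_{T_\varepsilon-1}^{T_\varepsilon}|\varrho*\dot\sigma|\ge c\delta'-C\delta'^2\ge c\delta'/2 .$$
Since $|\varrho*\dot\sigma|\le\|\varrho'\|_{L^1}\sup|\sigma-s|$, the theorem follows. ∎

## 6. Proof of Theorem 3

We find a cone that is invariant for the normal-mode equations whenever $\operatorname{Re}\lambda\ge0$. In this section $\tau,v,p$ refer to (2), and the other auxiliary symbols are local.

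### The profile

By scaling and Galilean invariance, take $s=1$, $v_+=0$ and $\bar p+\bar\tau=\gamma+1$. Write $\bar p=1+r$ and $\theta=-y\ge0$, and let a dot denote $d/d\theta$. The conservation laws give, for some $0<\ell<1$,
$$p_+=1-\ell,\qquad\bar v=r+\ell,\qquad r^2=\ell^2-\frac{2(\gamma-1)}{\gamma+1}\,q\,(z_+-\bar z).$$
Thus $r(0)=\ell$ and $\dot r\le0$. The wave is overdriven exactly when $r(\infty)>0$. Put
$$c=\frac{\gamma-1}\gamma\in\Big(0,\frac25\Big],\qquad M^2=\frac{\bar\tau}{\gamma\bar p},\qquad m=1-M^2=\frac{(2-c)r}{\bar p}.$$
Then $a_n=1/M-1$.

### The normal-mode equations

With $U_\lambda$ as in (6), define
$$\check U=e^{\lambda\theta}\Big(U_\lambda-\bar U'\int_0^\theta e^{-\lambda\theta'}d\theta'\Big).$$
Using $(A\bar U')'=E\bar U'$, we find
$$(A\check U)'+\lambda\,DF(\bar U)\check U=E\check U+F(\bar U)',\qquad A\check U(0)=-[\bar U].$$
Since $\varphi$ is constant behind the shock, the $z$-component of $\check U$ vanishes, and $E\check U=0$.

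Let $\tau,v,p$ be the perturbations of volume, velocity and pressure represented by $\check U$. Put $\Sigma=(\gamma\bar p\tau+\bar\tau p)/(\gamma-1)$. The equations become
$$(\tau+v)^{\cdot}=\lambda v+\dot r,\qquad(p-v)^{\cdot}=\lambda p+\dot r,\qquad\dot\Sigma=\dot r\,(\tau+p),$$
with initial values $2\ell$, $2\ell$ and $4\ell^2$.

Set $x_1=mp$, $x_2=p-v$ and $x_3=c\Sigma/\bar p=\tau+M^2p$. Then

$$\dot x_3=\dot r\,\frac{cx_1-(1-c)x_3}{\bar p},\qquad \dot x_1=\lambda\Big(\frac{2x_1}m-x_2\Big)+2\dot r-\dot x_3,\qquad\dot x_2=\frac{\lambda x_1}m+\dot r .\tag{26}$$

Initially $x_2=2\ell$, $x_3=4c\ell^2/(1+\ell)$ and $x_1=4\ell-x_3$.

The variables $X_\pm=x_1-(1\mp M)x_2$ diagonalize the $\lambda$-terms, with rates $\lambda/(1\mp M)$. Moreover $X_+=(1-M)(v+Mp)$ is a nonzero multiple of $l_n\check U$. Note that $X_+(0)>0$, which verifies Majda's condition.

### The cone

Define
$$H=|x_1|^2-m|x_2|^2-\frac{1-c}{2c}\,r\bar p\,|x_3|^2-k(r),\qquad k(r)=r^2\Big(\frac{20}3+\alpha r\Big),\quad\alpha=\frac{19}5-11c .$$
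We claim that $H>0$ for all $\theta\ge0$ when $\operatorname{Re}\lambda\ge0$.

At $\theta=0$,
$$\frac H{\ell^2}=16\Big(1-\frac{c\ell}{1+\ell}\Big)^2-\frac{4(2-c)\ell}{1+\ell}-\frac{8c(1-c)\ell^3}{1+\ell}-\frac{20}3-\alpha\ell .$$
On $0\le\ell\le1$ the derivative of the right side is at most $-(2-c)-\alpha\le-1$. Its value at $\ell=1$ is $8c^2-7c+\frac{23}{15}$, which has negative discriminant. So $H(0)>0$.

Next,

$$|x_1|^2-m|x_2|^2=\frac{(1+M)|X_+|^2-(1-M)|X_-|^2}{2M}.\tag{27}$$

Hence the $\lambda$-terms contribute nonnegatively to $\dot H$ while $H>0$. By (26), the other terms contribute $-\dot r\,\big(\mathcal Q-H/(2r\bar p)\big)$. Here, with $\xi=4cr$,
$$\begin{aligned}\mathcal Q={}&\frac{1+\xi}{2r\bar p}|x_1|^2-4\operatorname{Re}x_1+\frac m{2r\bar p}|x_2|^2+2m\operatorname{Re}x_2+\frac{(1-c)(1+\xi)}{4c}|x_3|^2\\&-\frac{2(1-c)}{\bar p}\Big(1-\frac{r\bar p}2\Big)\operatorname{Re}(x_1\overline{x_3})+k'-\frac k{2r\bar p}.\end{aligned}$$
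It suffices to prove $\mathcal Q\ge0$ for $0<r\le1$.

Minimizing in $x_3$ replaces $1+\xi$ in the first term by $1+\xi-\Lambda$, where
$$\Lambda=\frac{8c(1-c)\,r\,h}{1+\xi},\qquad h=\frac{(1-r\bar p/2)^2}{\bar p}=(1-r)^2\Big(1+\frac{r^2}{4\bar p}\Big).$$
We have $\sqrt c\,(1-c)<0.4$ and $\sqrt r\,h\le\frac{16}{25\sqrt5}+\frac1{128}<0.3$. Therefore

$$\Lambda\le\frac{0.48\sqrt\xi}{1+\xi}\le0.24 .\tag{28}$$

Minimizing in $x_1$ and $x_2$ now gives
$$\frac{\mathcal Q}r\ge\frac1r\Big(k'-\frac k{2r\bar p}\Big)-(4-2c)r-\frac{8\bar p}{1+\xi-\Lambda}.$$
The first term on the right is $\frac{40}3+3\alpha r-\frac{20/3+\alpha r}{2(1+r)}$, which is concave in $r$. It equals $10$ at $r=0$, and $\frac{35}3+\frac{11}4\alpha\ge22-30c$ at $r=1$. So it is at least $10+(12-30c)r$.

Put $\beta=8r-7\xi$. Then $-2\xi\le\beta\le8$ and $\xi\le8/5$. It remains to show $(10+\beta)(1+\xi-\Lambda)\ge8\bar p$, that is,

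$$2+3\xi+\xi\beta-\Lambda(10+\beta)\ge0 .\tag{29}$$

*If $\xi\le1/4$,* then (28) gives $\Lambda\le\frac12\sqrt\xi\le\frac19+\frac9{16}\xi$. The left side of (29) is at least $\frac19(8-\beta)-\frac{7\xi}{16}(6-\beta)$. This is nonnegative because $\frac{7\xi}{16}<\frac19$ and $\beta\le8$.

*If $1/4\le\xi\le8/5$,* use $\Lambda\le0.24$ and then $\beta\ge-2\xi$. The left side of (29) is at least $-0.4+3.48\xi-2\xi^2$. This concave function equals $0.345$ and $0.048$ at the endpoints.

So $\mathcal Q\ge0$, and $\dot H\ge\dot rH/(2r\bar p)$ while $H>0$. The claim follows.

### Conclusion

Since $r\ge r(\infty)>0$, the inequality $H>0$ and (27) give $1+|\check U|\le C|X_+|$. Hence
$$\dot X_+=\frac{\lambda X_+}{1-M}+O(|\dot r|\,|X_+|).$$
As $\dot r$ is integrable, $X_+\exp\big(-\lambda\int_0^\theta(1-M)^{-1}\big)$ stays bounded away from zero. By Lemma 4,
$$\Psi AU_\lambda=\exp\Big(-\lambda\int_0^\theta\frac{d\theta'}{1-M}\Big)\big(a_nl_n\check U+O(\rho^6|\check U|)\big)+o(1).$$
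So the limit in (6) is nonzero, and (E) holds. The statement about small activation energy follows from the last assertion of Lemma 4. ∎

## 7. Steady oblique detonations

Consider the steady two-dimensional reactive Euler equations of [1], with coordinates $(x_1,x_2)$ and velocity $(v_1,v_2)$. Assume, as there, that $v_1$ exceeds the sound speed $c_s$. Use $t=x_1$ and the stream function $x$ given by $dx=(v_1dx_2-v_2dx_1)/\tau$. With $\mathcal B=\frac12(v_1^2+v_2^2)+\frac{\gamma p\tau}{\gamma-1}$, the equations become

$$\begin{gathered}\Big(\frac\tau{v_1}\Big)_t-\Big(\frac{v_2}{v_1}\Big)_x=0,\qquad\Big(v_1+\frac{p\tau}{v_1}\Big)_t-\Big(\frac{pv_2}{v_1}\Big)_x=0,\qquad(v_2)_t+p_x=0,\\ \mathcal B_t=\frac{q\varphi z}{v_1},\qquad z_t=-\frac{\varphi z}{v_1}.\end{gathered}\tag{30}$$

This is (1) with $n=4$. The two acoustic fields are genuinely nonlinear [1]. The flux depends only on $p$ and $v_2/v_1$, so the two contact fields can be taken to be coordinate fields.

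Let $\mathsf S$ be the specific entropy and $\mathsf T$ the temperature. The Gibbs relation shows that, in the conserved variables,
$$\mathsf T\,D^2(-\mathsf S)=\frac{\mathsf T}{c_p}d\mathsf S^2+dv_2^2+\Big(dv_1+\frac\tau{v_1}dp\Big)^2+\tau^2\big(c_s^{-2}-v_1^{-2}\big)dp^2>0 .$$
So (H2) holds. Theorems 1 and 2 therefore apply to every oblique ZND wave satisfying (H1) and (H3), with perturbations prescribed on the inflow line $x_1=0$.

**Corollary 7.** *Take a wave of (2) with $v_+=0$ that satisfies (E), for example any wave in Theorem 3. Keep its upstream thermodynamic state, reactant fraction, heat release and rate. For all small $\epsilon>0$ there is an oblique ZND wave with upstream velocity $(1/\epsilon,0)$ and front slope $\epsilon s\tau_+$. It satisfies (S) and the downstream convergence statement of Theorem 1.*

*Proof.* Write $v_1=\epsilon^{-1}+\epsilon w$ and $j=1+\epsilon^2w$. Multiply $t$ and $x$ by $\epsilon$, and subtract $1/(2\epsilon^2)$ from $\mathcal B$. Then (30) becomes
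$$\Big(\frac\tau j\Big)_t-\Big(\frac{v_2}j\Big)_x=0,\quad\Big(w+\frac{p\tau}j\Big)_t-\Big(\frac{pv_2}j\Big)_x=0,\quad(v_2)_t+p_x=0,\quad\mathcal B_t=\frac{q\varphi z}j,\quad z_t=-\frac{\varphi z}j .$$
This system is smooth in $\epsilon$. At $\epsilon=0$, the quantity $\mathcal B-w-p\tau$ is the energy in (2). So the system is (2) together with a passive variable $\mathcal B$, which does not affect $\Psi$ or $\Delta$.

The profile and its noncharacteristic and Majda conditions persist for small $\epsilon$, as does the entropy increase across the shock. Lemma 4 does not use the entropy, and shows that (E) persists. For $\epsilon>0$, Theorem 1 applies. ∎
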